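\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\def\R{\mathbb R}
\def\Dx{\Delta_x}
\def\Dt{\partial_t}
\def\eb{\varepsilon}
\def\E{\mathcal E}
\def\cH{\mathcal H}
\def\F{\mathcal F}
\def\K{\mathcal K}
\def\D{\mathcal D}
\def\Z{\mathcal Z}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Quintic wave equation with fractional damping]{Energy-to-Strichartz estimates, uniqueness and smooth attractors for the quintic wave equation with fractional damping in bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Dirichlet problem for a semi-linear wave equation with damping $\gamma(-\Dx)^\alpha\Dt u$, $\gamma\ge0$, $\alpha\in[0,\frac12)$, in a smooth bounded domain of $\R^3$. The non-linearity may have the critical quintic growth and is subject only to the sign condition $f(u)u\ge-C$. We prove that the problem is globally well-posed, that the Strichartz norm of a solution is controlled by its energy, and that uniqueness holds in the class of all finite energy weak solutions. The usual Morawetz estimate is replaced by a Liouville theorem, proved by a Carleman estimate outside the light cone. For $\gamma,\alpha>0$ we also obtain a smoothing property and a smooth exponential attractor.
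\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega\subset\R^3$ be a smooth bounded domain. The subject of this paper is the problem
\begin{equation}\label{main}
\begin{cases}
\Dt^2u-\Dx u+\gamma(-\Dx)^\alpha\Dt u+f(u)=g,\quad x\in\Omega,\\
u|_{\partial\Omega}=0,\quad (u,\Dt u)|_{t=0}=\xi_0\in\E:=H^1_0(\Omega)\times L^2(\Omega),
\end{cases}
\end{equation}
where $\gamma\ge0$, $\alpha\in[0,\frac12)$, $g\in L^2(\Omega)$, and $f\in C^1(\R)$ satisfies
\begin{equation}\label{f}
|f'(s)|\le C(1+|s|^4),\qquad f(s)s\ge-C.
\end{equation}
We write $\xi_u=(u,\Dt u)$ and $F(s)=\int_0^sf$. The $L^2$ norm is $\|\cdot\|$, and $Q$ denotes increasing functions depending only on $\Omega,\gamma,\alpha,f$. An \emph{energy solution} on $[0,T]$ is a distributional solution with $\xi_u\in L^\infty(0,T;\E)$; no energy inequality is required. For such a solution $\xi_u$ is weakly continuous in $\E$. It is a \emph{Shatah--Struwe solution} if also $u\in L^5(0,T;L^{10}(\Omega))$.

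The known results depend on the order of the damping. Quintic growth is covered by \cite{KZ} for $\alpha>\frac12$ and by \cite{SZ} for $\alpha=\frac12$, under structural assumptions on $f$. For $\alpha\in(0,\frac12)$, Savostianov \cite{Sav} proved well-posedness in the Shatah--Struwe class, a dissipative Strichartz estimate and existence of smooth attractors when $|f'(s)|\le C(1+|s|^q)$ with $q<4$. He left the case $q=4$ open, the obstacle being the lack of finite speed of propagation. We know of no later solution.

For $\gamma=0$ or $\alpha=0$, global Shatah--Struwe solutions of the quintic equation were constructed in \cite{SS} in $\R^3$ and in \cite{BLP,KSZ} in bounded domains. Three limitations remain there. First, the proofs rest on Morawetz type identities and so need extra conditions. In \cite{KSZ} these are $F(s)\ge\kappa s^6-C$ and $f(s)s-4F(s)\ge-C$; see \cite{Nak} for non-coercive non-linearities in the whole space. Second, a bound of the Strichartz norm in terms of the energy is known in $\R^3$ \cite{BG} and on the torus \cite{SZ2}, but the Dirichlet theory does not provide one, see \cite{KSZ}. Third, uniqueness of energy solutions is known in $\R^3$ under a local energy inequality \cite{MP}. Without such a condition it is listed as open in \cite{CC}, even for solutions continuous in $\E$.

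Our aim is to treat the case $q=4$ with none of these limitations.

\begin{theorem}[see Corollary \ref{global} and Theorem \ref{uniq}]\label{T1}
Let $\gamma\ge0$, $\alpha\in[0,\frac12)$ and let \eqref{f} hold. For every $\xi_0\in\E$ and $T>0$, problem \eqref{main} has exactly one energy solution on $[0,T]$. It is a Shatah--Struwe solution, and
\begin{equation}\label{ets}
\|\xi_u(t)\|_\E+\|u\|_{L^5(t,t+1;L^{10}(\Omega))}\le Q(\|\xi_0\|_\E+\|g\|),\quad t\ge0.
\end{equation}
If $\gamma>0$, then for some $\beta>0$, all $t\ge0$ and $J_t=[\max\{0,t-1\},t]$,
\begin{equation}\label{dis}
\|\xi_u(t)\|_\E+\|\Dt u\|_{L^2(J_t;H^\alpha(\Omega))}+\|u\|_{L^5(J_t;L^{10}(\Omega))}\le Q(\|\xi_0\|_\E)e^{-\beta t}+Q(\|g\|).
\end{equation}
\end{theorem}

\begin{theorem}[see Theorems \ref{smooth} and \ref{attr}]
If in addition $\gamma>0$ and $\alpha>0$, then $\xi_u(t)\in(H^2\cap H^1_0)\times H^1_0$ for $t>0$. The solution semigroup has a global attractor and an exponential attractor, both bounded in this space.
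\end{theorem}

Nothing is claimed for growth faster than quintic.

We prove \eqref{ets} by the concentration-compactness method of Kenig and Merle \cite{KM}, with an extinction lemma playing the same role as in \cite{IP}. The damping disappears at small scales, so a failure of \eqref{ets} produces a solution of an undamped equation in $\R^3$ which is compact up to translations and dilations. Under \eqref{f} the virial identities have no sign and do not exclude this solution. We show instead that it must be a travelling wave. For the focusing power non-linearity, the corresponding rigidity statement was conjectured in \cite{DKM} and proved in \cite{CHS2}; unique continuation was applied to compact solutions in \cite{LRY}. Our limit non-linearity is not homogeneous, and we give an independent proof. It uses Rauch's pointwise argument \cite{Rauch}, Carleman weights of the type used in \cite{AS}, and an asymptotic expansion in the manner of \cite{AN}.

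For uniqueness we prove a local regularity criterion and then globalize it. The same two-step scheme was used for the Schr\"odinger equation in \cite{CHS1}. The Euclidean argument there relies on the endpoint Strichartz estimate, which fails for waves in three dimensions. We use instead time intervals of frequency dependent length, as in \cite{BGT}, and an induction on that length. The globalization is done by Baire's theorem.

The linear estimates are collected in Section 2. Global Shatah--Struwe solutions are obtained in Section 3, using the Liouville theorem of Section 4. Section 5 deals with energy solutions, Section 6 with smoothing, and Section 7 with attractors.

\section{Strichartz estimates in the linear case}
Let $A=-\Dx$ with Dirichlet conditions, $L=\Dt^2+\gamma A^\alpha\Dt+A$, $\Box=\Dt^2-\Dx$, $\partial=(\Dt,\nabla)$ and $\E_\sigma=D(A^{(1+\sigma)/2})\times D(A^{\sigma/2})$. For an interval $I$ put
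\[
Y(I)=L^5(I;L^{10}),\qquad N(I)=L^1(I;L^2),\qquad \|u\|_{X(I)}=\sup_I\|\xi_u\|_\E+\|u\|_{L^4(I;L^{12})}.
\]
By H\"older's inequality,
\begin{equation}\label{int}
\|u\|_Y^5\le\|u\|_{L^\infty L^6}\|u\|_{L^4L^{12}}^4\le C\|u\|_X^5.
\end{equation}

Let $1=\sum P_\lambda$, $\lambda=1,2,4,\dots$, be a smooth dyadic partition of unity in $\sqrt A$. We use the following standard consequences of the Gaussian heat kernel bound and elliptic regularity (see \cite{IvP}): for $2\le p\le q<\infty$,
\begin{equation}\label{LP}
\begin{gathered}
\|P_\lambda u\|_{L^q}\le C\lambda^{\frac3p-\frac3q}\|P_\lambda u\|_{L^p},\qquad \|\nabla P_\lambda u\|_{L^p}\le C\lambda\|P_\lambda u\|_{L^p},\\
\|P_\lambda u\|\le C\lambda^{\frac32}\|u\|_{L^1},\qquad \|u\|_{L^p}^2\le C\sum\nolimits_\lambda\|P_\lambda u\|_{L^p}^2.
\end{gathered}
\end{equation}

\begin{prop}\label{lin}
Let $I=[a,b]$, $|I|\le1$, and $Lv=G\in N(I)$ with $\xi_v(a)\in\E$. Then $\xi_v\in C(I;\E)$ and
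\begin{align}
\|v\|_{X(I)}&\le C(\|\xi_v(a)\|_\E+\|G\|_{N(I)}),\label{str}\\
\lambda^{3/10}\|P_\lambda v\|_{L^5(I\times\Omega)}&\le C(\|P_\lambda\xi_v(a)\|_\E+\|P_\lambda G\|_{N(I)}).\label{str5}
\end{align}
If $\gamma>0$, the right-hand side of \eqref{str} also bounds $\|\xi_v\|_{L^2(I;\E_\alpha)}$. If moreover $G=0$, then $\|\xi_v(t)\|_{\E_\alpha}\le C(t-a)^{-1/2}\|\xi_v(a)\|_\E$.
\end{prop}
\begin{proof}
By Duhamel's formula we may assume $G=0$, $a=0$. For $\gamma=0$ we quote \cite[Theorem 1.1]{BSS}: the $L^4L^{12}$ norm of a free Dirichlet wave is bounded by the $\E$ norm of its data, and the $L^5L^5$ norm by the $\E_{-3/10}$ norm.

Let $\gamma>0$. The Fourier coefficient of $v$ at the eigenvalue $\mu^2$ solves $y''+2\kappa y'+\mu^2y=0$ with $\kappa=\frac\gamma2\mu^{2\alpha}$. For all but finitely many modes $\kappa\le\mu/2$, and
\begin{equation}\label{mode}
y(t)=e^{-\kappa t}\Big(y(0)\cos\omega t+(y'(0)+\kappa y(0))\frac{\sin\omega t}\omega\Big),\qquad\omega=\sqrt{\mu^2-\kappa^2}.
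\end{equation}
Hence $\mu|y(t)|+|y'(t)|\le Ce^{-c\mu^{2\alpha}t}(\mu|y(0)|+|y'(0)|)$ for all modes. This gives the bounds in $\E$ and $\E_\alpha$, and also
\[
\|\Box P_\lambda v\|_{N(I)}=\gamma\|A^\alpha\Dt P_\lambda v\|_{N(I)}\le C\|P_\lambda\xi_v(0)\|_\E.
\]
So the undamped estimates apply to each $P_\lambda v$. We sum the $L^4L^{12}$ bounds by the last inequality in \eqref{LP}.
\end{proof}

Functions on $\Omega$ are extended by zero. On $\cH=\dot H^1(\R^3)\times L^2(\R^3)$ we have the isometries
\[
D_{x,r}(\phi_0,\phi_1)=\big(r^{1/2}\phi_0(x+r\,\cdot),\ r^{3/2}\phi_1(x+r\,\cdot)\big).
\]
If $x_n\in\overline\Omega$ and $r_n\to0$, then along a subsequence $(\Omega-x_n)/r_n$ converges to a \emph{limit domain} $\Omega_*$, which is $\R^3$ or a half-space. The next lemma says that a concentrated linear wave cannot refocus in a short time.

\begin{lemma}\label{ext}
Let $\phi\in C_0^\infty(\Omega_*)^2$, $Lv_n=0$ and $D_{x_n,r_n}\xi_{v_n}(0)=\phi$. If $t_n\to0$ and $t_n/r_n\to\infty$, then $\|v_n(t_n)\|_{L^6}\to0$.
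\end{lemma}
\begin{proof}
Let $v_n^0$ be the undamped wave with the same data. Since $|\omega-\mu|te^{-\kappa t}\le\kappa/\mu$, formula \eqref{mode} gives
\[
\sup_{t\le1}\|v_n(t)-e^{-\frac\gamma2tA^\alpha}v^0_n(t)\|_{H^1}\le C\|\xi_{v_n}(0)\|_{\E_{2\alpha-1}}.
\]
The right-hand side tends to zero because $\xi_{v_n}(0)\rightharpoonup0$ in $\E$ and $2\alpha<1$. The operators $e^{-\frac\gamma2tA^\alpha}$ are contractions in $L^6$, by subordination to the heat semigroup. So we may assume $\gamma=0$. Then $v_n(t)$ is supported in $|x-x_n|\le t+Cr_n$, and its space-time derivatives of order $j\le2$ are $O(r_n^{1-j})$ in $L^2(\Omega)$.

We may assume $x_n\to x_*$. Fix a smooth vector field $Z$ on $\overline\Omega$, tangent to $\partial\Omega$, with $|Z(x_*)|=1$. Put $\ell_n(x)=Z(x_n)\cdot(x-x_n)$ and $w_n=tZ\cdot\nabla v_n+\ell_n\Dt v_n$. Then $w_n$ vanishes on $\partial\Omega$, $\xi_{w_n}(0)$ is bounded in $\E$, and
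\[
\Box w_n=2(Z-Z(x_n))\cdot\nabla\Dt v_n+t[Z\cdot\nabla,\Dx]v_n,\qquad\|\Box w_n(t)\|\le C(t+r_n)/r_n.
\]
Hence, uniformly for $0\le t\le2t_n$,
\begin{equation}\label{boost}
\frac{r_n}{t_n}\|w_n(t)\|_{L^6}\le C\Big(\frac{r_n}{t_n}+t_n\Big)\to0.
\end{equation}

Suppose the lemma fails. Since $\|v_n(t_n)\|\le Cr_n$, there are points $y_n$ with $|v_n(t_n,y_n)|\ge cr_n^{-1/2}$. The functions $r_n^{1/2}v_n(t_n+r_nt,y_n+r_nx)$ are bounded in $L^\infty_tW^{1,6}_x$, and their data are bounded in $\cH$. So a subsequence converges weakly to a non-zero finite energy free wave $V$ in $\R^3$ or in a half-space, with the Dirichlet condition. By \eqref{boost},
\[
(Z(x_*)\cdot\nabla+c_*\Dt)V=0,\qquad c_*=\lim\ell_n(y_n)/t_n.
\]
In the half-space case $Z(x_*)$ is tangent to the boundary, so this relation survives odd reflection. The Fourier transforms of the data of $V$ are then supported in the null set $\{\zeta:Z(x_*)\cdot\zeta=\pm c_*|\zeta|\}$. Thus $V=0$, a contradiction.
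\end{proof}

\section{Shatah--Struwe global solutions for the quintic equation}
Choose $C_*>|f(0)|$ with $f(s)\operatorname{sgn}s\ge-C_*$, and set $h(s)=\operatorname{sgn}s\,(f(s)\operatorname{sgn}s-C_*)_+$. Then $|f-h|\le C_*$ and $h$ vanishes near zero. Thus for some $C_0$ the function $h$ belongs to
\[
\F=\{h\text{ locally Lipschitz}:\ h(0)=0,\ sh(s)\ge0,\ |h'(s)|\le C_0s^4\text{ a.e.}\}.
\]
This class is compact for locally uniform convergence and invariant under $h\mapsto h_r:=r^{5/2}h(r^{-1/2}\cdot)$. We put $H(s)=\int_0^sh\ge0$ and $E(\xi_u)=\frac12\|\xi_u\|_\E^2+\int H(u)\,dx$.

Proposition \ref{lin} gives the usual local theory for $Lu+f(u)=G$ and for $Lu+h(u)=G$, with $G\in N$. There is a unique local solution in $Y$. It is continuous in $\E$, satisfies the energy identity, and continues as long as its $Y$ norm is finite. Its $X$ norm is controlled by the data, $G$ and the $Y$ norm. We also have \emph{stability}. Let $u,\tilde u$ be solutions on $I=[a,b]$, $|I|\le1$, with right-hand sides $G,\tilde G$, and let $\|\tilde u\|_{Y(I)}\le K$. Then
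\begin{equation}\label{stab}
\|u-\tilde u\|_{X(I)}\le C_K\big(\|\xi_u(a)-\xi_{\tilde u}(a)\|_\E+\|G-\tilde G\|_{N(I)}\big),
\end{equation}
provided that the bracket is at most some $\eb_K>0$, or that $\|u\|_{Y(I)}\le K$ too. (Split $I$ into intervals with small $Y$ norm and apply \eqref{str}.)

The same theory holds for the \emph{limit equation}
\begin{equation}\label{lim}
\Box U+h_*(U)=0,\qquad h_*\in\F,
\end{equation}
in $\R^3$, or in a half-space with the Dirichlet condition. There it is uniform in $h_*$ and valid on intervals of any length, in both time directions. Solutions of \eqref{lim} are always taken continuous in $\cH$ and locally in $Y$.

\begin{Def}
A solution $U$ of \eqref{lim} in $\R^3$, with maximal interval of existence $I$, is \emph{compact} if there are $r(t)>0$, $x(t)\in\R^3$ and a compact set $\K\subset\cH\setminus\{0\}$ such that $D_{x(t),r(t)}\xi_U(t)\in\K$ for all $t\in I$.
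\end{Def}

Since $D_{y,s}\rightharpoonup0$ as $|y|+|\log s|\to\infty$, such a set $\K$ has the following property:
\begin{equation}\label{proper}
\text{if }\zeta_k\in\K\text{ and }D_{y_k,s_k}\zeta_k\text{ converges in }\cH,\text{ then }(y_k,\log s_k)\text{ is bounded.}
\end{equation}
Theorem \ref{rigid} below states that compact solutions do not exist. Here we deduce the key estimate from it.

\begin{theorem}\label{key}
For every $R$ there are $\delta>0$ and $K$ such that $\|u\|_{Y(I)}\le K$ for every Shatah--Struwe solution of \eqref{main} on an interval $I$ with $|I|\le\delta$ and $\sup_I\|\xi_u\|_\E+\|g\|\le R$.
\end{theorem}

Call a sequence $u_n\in X(I_n)$, $I_n=[t_n^-,t_n^+]$, \emph{admissible} if $|I_n|\to0$, $\|Lu_n+h(u_n)\|_{N(I_n)}\to0$, and its \emph{level} $\limsup_n\sup_{I_n}E(\xi_{u_n})$ is finite. Suppose Theorem \ref{key} is false. Since $f-h$ is bounded, there is an admissible sequence with $\|u_n\|_{Y(I_n)}\to\infty$. Let $E_c$ be the infimum of the levels of such sequences. It is attained, by a diagonal argument, and we call the sequences attaining it \emph{critical}.

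A \emph{frame} is a sequence $(t_n,x_n,r_n)$ with $t_n\in I_n$, $x_n\in\overline\Omega$, $r_n\to0$. Put
\[
u_n^\sharp(t,x)=r_n^{1/2}u_n(t_n+r_nt,x_n+r_nx),\qquad\tau_n=(t_n^+-t_n)/r_n.
\]
The norms of $X$, $Y$, $N$ are invariant under this scaling. We pass to subsequences freely. In particular we assume that the limit domain $\Omega_*$ exists, $h_{r_n}\to h_*$, $\tau_n\to\tau\in[0,\infty]$ and $\xi_{u_n^\sharp}(0)\rightharpoonup\phi$. Let $U$ solve \eqref{lim} in $\Omega_*$ with data $\phi$, on its maximal forward interval $[0,T_+)$.

\begin{lemma}\label{conv}
Let $u_n$ be admissible.

\textup{(i)} If $\|u_n^\sharp\|_{Y(0,\tau_n)}$ is bounded, then $\tau\le T_+$ and $U\in Y(0,\tau)$. Moreover $\xi_{u_n^\sharp}(s_n)\rightharpoonup\xi_U(s)$ whenever $s_n\in[0,\tau_n]$ and $s_n\to s<\infty$.

\textup{(ii)} If $\xi_{u_n^\sharp}(0)\to\phi$ strongly and $T<T_+$, then on $[0,\min\{T,\tau_n\}]$ we have $\sup\|\xi_{u_n^\sharp}-\xi_U\|_\cH+\|u_n^\sharp-U\|_Y\to0$.

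\textup{(iii)} If $\xi_{u_n^\sharp}(0)\to\phi$ strongly and $U\in Y(0,T_+)$, then $T_+=\infty$ and $\|u_n^\sharp-U\|_{Y(0,\tau_n)}\to0$.
\end{lemma}
\begin{proof}
(i) The rescaled damping has coefficient $\gamma r_n^{1-2\alpha}$. Tested against $\varphi\in C_0^\infty(\Omega_*)$, it is $O(r_n^{1-2\alpha}\|\varphi\|_{H^1})$. By the equation, the maps $\xi_{u_n^\sharp}$ are weakly equicontinuous. The Arzel\`a--Ascoli and Rellich theorems give a limit which solves \eqref{lim}, has data $\phi$ and belongs to $Y$. By uniqueness it is $U$.

(ii) Stop $u_n^\sharp$ if its $Y$ norm reaches $\|U\|_{Y(0,T)}+1$, and apply (i) up to the stopping time. The energies of the data converge to the energy of $U$, which is conserved. The energy of $u_n$ increases by at most $o(1)$. Fatou's lemma for the potential energy therefore gives $\limsup\|\xi_{u_n^\sharp}(s_n)\|_\cH\le\|\xi_U(s)\|_\cH$. So the convergence in (i) is strong, hence uniform in time. The $X$ norms are bounded, so \eqref{int} gives convergence in $Y$. In particular the stopping value is not reached for large $n$.

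(iii) By (ii) it suffices to show that $\limsup_n\|u_n^\sharp\|_{Y(T,\tau_n)}\to0$ as $T\to\infty$. Suppose first that $h=0$ and $Lu_n=0$. By \eqref{str} and density we may take $\xi_{u_n^\sharp}(0)=\phi\in C_0^\infty(\Omega_*)^2$. The claim then follows from Lemma \ref{ext} and \eqref{int}.

In general, take a small $\eb$ and choose $T$ with $\|U\|_{Y(T,\infty)}\le\eb$. The free wave starting from $\xi_U(T)$ has norm at most $2\eb$ in $Y(T,\infty)$. By (ii) and the linear case, the solution of $Lv=0$ starting from $\xi_{u_n}(t_n+r_nT)$ has $Y$ norm at most $3\eb$ up to $t_n^+$, for large $n$. It solves the non-linear equation with error $O(\eb^5)$. So \eqref{stab} gives $\|u_n^\sharp\|_{Y(T,\tau_n)}\le4\eb$.
\end{proof}

\begin{lemma}\label{split}
Let $u_n$ be critical, $\|u_n\|_{Y(t_n,t_n^+)}\to\infty$ and $\phi\ne0$. Then $\xi_{u_n^\sharp}(0)\to\phi$ strongly and $\|U\|_{Y(0,T_+)}=\infty$.
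\end{lemma}
\begin{proof}
Choose $\phi_n\in\E$ with $D_{x_n,r_n}\phi_n\to\phi$, and put $\psi_n=\xi_{u_n}(t_n)-\phi_n$. The inequality $|H(a+b)-H(a)-H(b)|\le C(|a|^5|b|+|a||b|^5)$ and the weak convergence $D_{x_n,r_n}\psi_n\rightharpoonup0$ give
\[
E(\xi_{u_n}(t_n))=E(\phi_n)+E(\psi_n)+o(1).
\]
Suppose $\|\psi_n\|_\E\ge c>0$. Then both energies on the right stay below $E_c$ by a fixed amount. By the definition of $E_c$, the solutions $v_n,w_n$ of $Lu+h(u)=0$ with data $\phi_n,\psi_n$ exist on $[t_n,t_n^+]$ and are bounded in $Y$. By Lemma \ref{conv}, $\|v_n^\sharp-U\|_{Y(0,\tau_n)}\to0$ and $1_{[0,\tau_n]}w_n^\sharp\to0$ in $L^2_{loc}$. Approximating $U$ in $Y$ by bounded functions with compact support, we obtain
\[
\|h(v_n+w_n)-h(v_n)-h(w_n)\|_N\le C\big\||v_n|^4|w_n|+|v_n||w_n|^4\big\|_N\to0.
\]
Now \eqref{stab} with $\tilde u=v_n+w_n$ bounds $u_n$ in $Y(t_n,t_n^+)$, a contradiction. So $\psi_n\to0$. The last assertion follows from Lemma \ref{conv}(iii).
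\end{proof}

\begin{lemma}\label{PS}
Let $u_n$ be critical, $\|u_n\|_{Y(t_n^-,t_n)}\ge1$ and $\|u_n\|_{Y(t_n,t_n^+)}\to\infty$. Then in some frame $(t_n,x_n,r_n)$ a subsequence of $\xi_{u_n^\sharp}(0)$ converges strongly to a non-zero limit.
\end{lemma}
\begin{proof}
Let $J_n\subset I_n$ have right end $t_n$ and $\|u_n\|_{Y(J_n)}=1$. Then $\|u_n\|_{X(J_n)}\le C$. Since $|J_n|\to0$, the functions $u_n(t)$ converge in $L^2$, uniformly for $t\in J_n$, to some $u_*\in H^1_0$. Apply \eqref{int} to $u_n-\tilde u$, where $\tilde u(x)$ is smooth and close to $u_*$ in $L^6$. The $Y$ and $L^4L^{12}$ norms of $\tilde u$ on $J_n$ tend to zero. So there are $t_n'\in J_n$ with $\|u_n(t_n')-u_*\|_{L^6}\ge c>0$.

A bounded sequence in $\dot H^1(\R^3)$ which does not tend to zero in $L^6$ has, after translations and dilations, a non-zero weak limit point \cite{Ger}. Let $x_n,r_n$ be the corresponding parameters for $u_n(t_n')-u_*$. This sequence tends to zero in $L^2$, so $r_n\to0$, and we may take $x_n\in\overline\Omega$. The rescalings of $u_*$ tend weakly to zero. Hence Lemma \ref{split} applies in the frame $(t_n',x_n,r_n)$.

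Choose $T<T_+$ with $\|U\|_{Y(0,T)}=2$. By Lemma \ref{conv}(ii), $(t_n-t_n')/r_n<T$ for large $n$. Thus $D_{x_n,r_n}\xi_{u_n}(t_n)\to\xi_U(s)\ne0$ for some $s\le T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Lemmas \ref{PS} and \ref{split} give a critical sequence and a frame in which the data converge strongly and $\|U\|_{Y(0,T_+)}=\infty$. Let $s_k\to T_+$. By Lemma \ref{conv}(ii) we can choose $n_k$ so that $\|\xi_{u^\sharp_{n_k}}(s_k)-\xi_U(s_k)\|_\cH\le1/k$, while the $Y$ norms of $u_{n_k}^\sharp$ before and after $s_k$ both tend to infinity. By Lemma \ref{PS}, a subsequence of $\xi_U(s_k)$ converges, up to translations and dilations, to a non-zero limit. Let $B(x(s),r(s))$ be a smallest ball containing half of $\int|\partial U(s)|^2dx$. It follows that $D_{x(s),r(s)}\xi_U(s)$, $0\le s<T_+$, stays in a compact set $\K\subset\cH\setminus\{0\}$.

Now rescale $U$ around $(s_k,x(s_k),r(s_k))$, with $s_k\to T_+$. Along a subsequence the data, the non-linearities and the domains converge. Let $U'$ be the maximal solution of the limit problem. The proof of Lemma \ref{conv}(ii) applies here in both time directions. The $Y$ norm of $U$ is infinite after $s_k$ and tends to infinity before $s_k$. Therefore the rescaled solutions converge to $U'$ in $C(J;\cH)$ on every compact subinterval $J$ of its lifespan, and the corresponding original times tend to $T_+$. By \eqref{proper}, each $\xi_{U'}(t)$ is a translate and dilate of an element of $\K$.

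It remains to remove the boundary. If $\Omega_*$ is a half-space, multiplying \eqref{lim} by the derivative of $U$ in the normal direction gives
\[
\int_0^{T_+}\!\!\int_{\partial\Omega_*}|\partial_\nu U|^2\,d\sigma\,dt\le C\sup_t\|\xi_U(t)\|^2_\cH<\infty.
\]
The zero extension of $U$ solves \eqref{lim} in $\R^3$ up to the source $\partial_\nu U\,d\sigma$. The integral above is scale invariant and its tail tends to zero. Hence this source disappears in the limit, and $U'$ solves the limit equation in all of $\R^3$. Its interval of existence is still maximal, because the $Y$ norm is infinite near a finite end. Thus $U'$ is a compact solution, contradicting Theorem \ref{rigid}.
\end{proof}

\begin{cor}\label{global}
For every $\xi_0\in\E$, problem \eqref{main} has a unique global Shatah--Struwe solution. It satisfies \eqref{ets}, and also \eqref{dis} if $\gamma>0$. For each $T$, the map $\xi_0\mapsto\xi_u\in C([0,T];\E)$ is Lipschitz on bounded sets.
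\end{cor}
\begin{proof}
Since $-C|s|\le F(s)\le C(1+s^6)$, the energy identity bounds $\|\xi_u(t)\|_\E$. Theorem \ref{key} then gives global existence and \eqref{ets}, and \eqref{stab} gives the Lipschitz property.

Let $\gamma>0$. For small $\eb>0$ consider
\[
\Phi=\tfrac12\|\xi_u\|_\E^2+(F(u),1)-(g,u)+\eb(u,\Dt u)+\tfrac{\eb\gamma}2\|A^{\alpha/2}u\|^2.
\]
By \eqref{f}, $\Phi'\le-c\|\xi_u\|_\E^2+C(1+\|g\|^2)$ and
\[
c\|\xi_u\|_\E^2-C(1+\|g\|^2)\le\Phi\le C(1+\|g\|^2+\|\xi_u\|_\E^6).
\]
Thus $\Phi'\le-1$ whenever $\Phi\ge C_1(1+\|g\|^6)$, with $C_1$ large. This yields
\[
\|\xi_u(t)\|^2_\E\le C(1+\|g\|^6)+C(C\|\xi_0\|_\E^6-t)_+.
\]
By \eqref{ets} and Proposition \ref{lin}, the left-hand side of \eqref{dis} is at most $Q(\sup_{J_t}\|\xi_u\|_\E+\|g\|)$. So it is bounded by $Q(\|g\|)$ for $t\ge1+C\|\xi_0\|_\E^6$, and by $Q(\|\xi_0\|_\E)+Q(\|g\|)$ for all $t$. Enlarging $Q$ gives \eqref{dis}.
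\end{proof}

\section{Non-existence of compact solutions}
\begin{theorem}\label{rigid}
For no $h\in\F$ does the equation $\Box U+h(U)=0$ in $\R^3$ have a compact solution.
\end{theorem}

Suppose that $U$ is a compact solution on $I=(T_-,T_+)$. Constants may now depend on $U$. We extend $U$ by zero for $t\notin I$ and write $z=(t,x)$. Put
\[
e=\tfrac12|\partial U|^2+H(U),\qquad e_0=|\partial U|^2+U^6,\qquad E=\int e\,dx,\qquad\mathbf p=-\int\Dt U\,\nabla U\,dx.
\]
Both $E$ and $\mathbf p$ are conserved, and $\Dt e=\operatorname{div}(\Dt U\nabla U)$. Since $H\ge0$, the usual local energy inequalities hold. Moreover $|\mathbf p|<E$: equality would force $\nabla U=-\Dt U\,\mathbf p/|\mathbf p|$, which in $\cH$ means $\xi_U=0$. Set $\mathbf v=\mathbf p/E$.

The local existence time is uniform on $\K$, so $r(t)\le C\dist(t,\partial I)$. By \eqref{proper}, $x(t)$ and $\log r(t)$ are locally bounded. By compactness, for every $\eb>0$ there is $R_\eb$ such that
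\begin{equation}\label{tight}
\int_Oe_0(t)\,dx\le\eb\qquad\text{if}\quad O\cap B(x(t),R_\eb r(t))=\emptyset\quad\text{or}\quad|O|\le r(t)^3/R_\eb.
\end{equation}

\begin{lemma}\label{point}
For almost every $z\in I\times\R^3$,
\[
|U(z)|\le C\delta(z)^{-1/2},\qquad\delta(z):=\min\{r(t)+|x-x(t)|,\ \dist(t,\partial I)\}.
\]
\end{lemma}
\begin{proof}
The free wave with data $\xi_U(T)$ at time $T$, evaluated at a fixed time, tends weakly to zero as $T\to T_-$. By compactness it suffices to check this for rescalings of fixed data, with the Fourier transforms of the data and of the test function in $C_0^\infty(\R^3\setminus0)$. If $r(T)\to0$ or $\infty$, the Fourier supports become disjoint. Otherwise $T_-=-\infty$ and dispersive decay applies. Put $U_z^\pm(y)=U(t\pm|y|,x+y)$. Duhamel's and Kirchhoff's formulas now give, for almost every $z$,
\begin{equation}\label{duh}
|U(z)|\le C_1\int_{\R^3}|U_z^-(y)|^5\,\frac{dy}{|y|}.
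\end{equation}

Let $\psi$ be a $1$-Lipschitz function with range in a compact subset of $I$, and let $U_\psi(x)=U(\psi(x),x)$. The energy density on the graph $t=\psi(x)$ is
\[
e+\Dt U\,\nabla U\cdot\nabla\psi\ge\tfrac12|\nabla U_\psi|^2.
\]
Hence $\|\nabla U_\psi\|^2\le2E$. Applying the Sobolev and Hardy inequalities to truncated cones, we get
\begin{equation}\label{cone}
\|U_z^\pm\|_{L^6}+\big\||y|^{-1}U_z^\pm\big\|\le C.
\end{equation}

We also need a local version. Let $B=B(z_0,b)\subset\R^4$ with $b<\dist(t_0,\partial I)$, and let $\mathfrak e=\int_{B(x_0,4b)}e_0(t_0)dx$. If $|\psi-t_0|\le b$, the local energy inequality bounds $\nabla U_\psi$ in $L^2(B(x_0,b))$ by $C\mathfrak e^{1/2}$. Integrating $\Dt U$ in time bounds $U_\psi$ in the same space by $Cb(\mathfrak e^{1/2}+\mathfrak e^{1/6})$. So for every light cone,
\begin{equation}\label{loc}
\|(1_BU)^\pm_z\|_{L^6}\le C(\mathfrak e^{1/2}+\mathfrak e^{1/6}).
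\end{equation}

Take $b=c\delta(z_0)$. By \eqref{tight}, $\mathfrak e$ is as small as we wish if $c$ is small, uniformly in $z_0$. By \eqref{cone}, \eqref{loc} and H\"older's inequality we may then assume
\begin{equation}\label{schur}
C_1\int|(1_BU)_z^\pm|^4\,\frac{dy}{|y|}\le\frac14\quad\text{for all }z.
\end{equation}
For $z\in B$ let $\sigma(z)=\dist(z,\partial B)$ and
\[
\mathcal Tw(z)=C_1\int_{|y|<\sigma(z)/4}(U^4w)(t-|y|,x+y)\frac{dy}{|y|}.
\]
By \eqref{duh} and \eqref{cone}, $|U|\le\mathcal T|U|+C_2\sigma^{-1/2}$ in $B$. On the set of integration $\sigma\ge\sigma(z)/2$, so $\mathcal T\sigma^{-1/2}\le\frac12\sigma^{-1/2}$. Hence $w=(|U|-2C_2\sigma^{-1/2})_+$ satisfies $w\le\mathcal Tw$. Fubini's theorem and \eqref{schur} for forward cones give
\[
\int_BU^4w\le\int_BU^4\,\mathcal Tw\le\frac14\int_BU^4w<\infty.
\]
Thus $w=0$, and $|U|\le Cb^{-1/2}$ on $B(z_0,b/2)$.
\end{proof}

The next lemma is linear. It says that a non-radiating wave either vanishes outside the light cone or has a homogeneous leading term there. On $\D=\{|x|>|t|\}$ we use the coordinates
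\[
t=\rho\sinh\tau,\qquad x=\omega\rho\cosh\tau,\qquad\rho=e^s=\sqrt{|x|^2-t^2},\qquad\omega\in\mathbb S^2.
\]

\begin{lemma}\label{multi}
Let $\xi_w\in L^\infty(\R;H^1\times L^2)$ and $\|\partial w(t)\|_{L^2(|x|>|t|)}\to0$ as $|t|\to\infty$. Suppose that $\Box w=Vw$ in $\D$, where $V\in L^\infty(\D)$ and, for some $M\ge1$,
\begin{equation}\label{V}
(|x|+\rho^2)|V|\le M/|x|\quad\text{in }\D\cap\{|x|\ge M\}.
\end{equation}
Then either $w=0$ in $\D$, or there are an integer $k\ge1$ and a non-zero $\phi\in L^2(\R\times\mathbb S^2)$ such that
\begin{equation}\label{lead}
\lambda^{k+1}w(\lambda z)\to\rho^{-k}|x|^{-1}\phi(\tau,\omega)\quad\text{in }L^2_{loc}(\D)\text{ as }\lambda\to\infty.
\end{equation}
Moreover $\|\phi\|\le C(k,M)\sup_t\|\nabla w(t)\|$.
\end{lemma}
\begin{proof}
In this proof $r=|x|$. Put $W=rw$ and
\[
\|w\|_m^2=\int_\D\rho^{2m-2}w^2\,dx\,dt=\int e^{2ms}W^2\,ds\,d\tau\,d\omega.
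\]
A direct computation gives
\[
(\partial_s^2+\mathcal L)W=\Psi:=-\rho^2r\,\Box w,\qquad\mathcal L=-\partial_\tau^2+\cosh^{-2}\tau\,\Delta_\omega.
\]
On spherical harmonics of degree $\ell$, $\mathcal L$ is the P\"oschl--Teller operator $-\partial_\tau^2-\ell(\ell+1)\cosh^{-2}\tau$. Its spectrum is $[0,\infty)\cup\{-1,-4,\dots,-\ell^2\}$. So $\mathcal L$ is self-adjoint in $L^2(\R\times\mathbb S^2)$, with spectrum $[0,\infty)\cup\{-k^2:k\ge1\}$.

Let $m\in\{\frac14,\frac54,\frac94,\dots\}$. If $\operatorname{Re}\zeta=m$, then $|\zeta^2+a|\ge m^2$ for $a\ge0$, and $|\zeta^2-k^2|\ge m/4$. Applying the transform $\widehat W(\zeta)=\int e^{\zeta s}W\,ds$ and Plancherel's theorem, we obtain the Carleman estimate
\begin{equation}\label{carl}
\|w\|_m\le\frac4m\|\rho^2\Box w\|_m\qquad\text{whenever }\|w\|_m<\infty.
\end{equation}

\emph{Step 1: $\|w\|_{1/4}<\infty$.} We have the trace bounds
\begin{equation}\label{trace}
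\|rw(t,r\,\cdot)\|^2_{L^2(\mathbb S^2)}\le C\min\{\|w(t)\|^2_{H^1},\ r\|\nabla w(t)\|^2\}.
\end{equation}
Let $\Theta$ be a spherical harmonic and $\psi(t,r)=r\int w(t,r\omega)\Theta(\omega)d\omega$. Then $\psi$ is bounded, and the equation gives $|\Dt^2\psi-\partial_r^2\psi|\le Cr^{-2}$ for $r>|t|$. Integrate $(\Dt\mp\partial_r)\psi$ along the rays $(t\pm T,r+T)$, $T>0$. These rays stay in $r>|t|$, and the boundary terms tend to zero in $L^2_r$ as $T\to\infty$, by assumption. Hence $|\partial_r\psi|\le C/r$, and
\[
|\psi(t,r)|^3\le3\int_r^\infty\psi^2|\partial_r\psi|\le C/r.
\]
Since $\int_{-r}^r(r^2-t^2)^{-3/4}dt=cr^{-1/2}$ and $\frac12+\frac23>1$, each harmonic component of $w$ has finite norm $\|\cdot\|_{1/4}$. Next, $\rho^2|V|\le C(1+r)^{-1}$ in $\D$, so \eqref{trace} gives
\begin{equation}\label{start}
\|\rho^2Vw\|^2_{1/4}\le C\sup_t\|\nabla w\|^2\int_0^\infty\frac{r^{1/2}\,dr}{(1+r)^2}<\infty.
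\end{equation}
We apply \eqref{carl} to each component and sum the squares.

\emph{Step 2: the alternative.} Suppose $\|w\|_m<\infty$ for $m=k-\frac34$. Since $\rho^2|V|\le C\min\{1,\rho^{-1}\}$, both $\|\rho^2\Box w\|_m$ and $\|\rho^2\Box w\|_{m+1}$ are finite. Hence $\widehat\Psi$ is holomorphic in the strip $m<\operatorname{Re}\zeta<m+1$, with bounded $L^2$ norms on vertical lines. In this strip $(\zeta^2+\mathcal L)^{-1}$ has a simple pole at $\zeta=k$ and is bounded away from that point. Shifting the contour in the inversion formula gives
\[
W=e^{-ks}\phi_k+W',\qquad e^{(m+1)s}W'\in L^2,\qquad\phi_k=-\tfrac1{2k}\Pi_k\widehat\Psi(k),
\]
where $\Pi_k$ is the projector on $\ker(\mathcal L+k^2)$. In particular
\begin{equation}\label{res}
\|\phi_k\|\le C(\|\rho^2\Box w\|_m+\|\rho^2\Box w\|_{m+1}).
\end{equation}
If $\phi_k\ne0$, we obtain \eqref{lead}. Otherwise $\|w\|_{m+1}<\infty$ and we repeat the step. If all $\phi_k$ vanish, then \eqref{carl} gives $\|w\|_m\le\frac4m\|\rho^2V\|_{L^\infty}\|w\|_m$ for arbitrarily large $m$. Hence $w=0$ in $\D$.

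\emph{Step 3: the bound on $\phi$.} Let $\tilde w=\chi(x/M)w$, where $\chi$ is smooth, vanishes for $|x|\le1$ and equals $1$ for $|x|\ge2$. This function has the same limit \eqref{lead}, and $\|\tilde w\|_m<\infty$ for $m=\frac14,\dots,k-\frac34$. Put $K=\sup_t\|\nabla w\|$. The term $\Box\tilde w-V\tilde w$ is supported in the bounded set $\D\cap\{|x|\le2M\}$, and its $L^2$ norm is at most $C(M)K$. By \eqref{V} and the computation \eqref{start},
\[
\|\rho^2\Box\tilde w\|_{1/4}\le C(M)K,\qquad\|\rho^2\Box\tilde w\|_{m+1}\le C(m,M)(\|\tilde w\|_m+K).
\]
Induction with \eqref{carl}, followed by \eqref{res} for $\tilde w$, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
We shall apply Lemma \ref{multi} to the differences $w_z=U(\cdot+z)-U$, $z\in\R^4$. Where both terms solve the equation,
\begin{equation}\label{diff}
\Box w_z=V_zw_z,\qquad|V_z|\le C(U^4+U(\cdot+z)^4).
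\end{equation}
If $\partial U\in L^\infty(\R;L^2)$, then $\xi_{w_z}\in L^\infty(\R;H^1\times L^2)$.

\emph{Step 1: every compact solution is global.} Otherwise, by time reversal and translation, we may assume $T_-=0$. Then $r(t)\to0$ as $t\to0$, and $x(t)$ stays bounded by the local energy inequality. After a translation, $x(t_n)\to0$ for some $t_n\to0$. By \eqref{tight} and the local energy inequality, $U$ is supported in the cone $|x|\le t$. In particular $U(t)\to0$ in $L^2$ as $t\to0$. If $T_+<\infty$, the same argument shows that $U$ is also supported in a backward cone with vertex at time $T_+$. In either case the zero extension satisfies $\partial U\in L^\infty(\R;L^2)$ and solves the equation away from the vertices.

Suppose $T_+=\infty$ and consider a layer $t-C\le|x|\le t$. We claim that $r(t)+|x-x(t)|\ge ct$ in the layer for large $t$. If not, then $r(t_n)=o(t_n)$ and $|x(t_n)|/t_n\to1$ along some $t_n\to\infty$. But $\int xe\,dx=t\mathbf p$, so \eqref{tight} gives $x(t_n)/t_n\to\mathbf v$, whereas $|\mathbf v|<1$. This proves the claim. By Lemma \ref{point}, $|U|\le Ct^{-1/2}$ in the layer. Also, the layer meets $B(x(t),R_\eb r(t))$ only if $r(t)\ge c_\eb t$, and its volume is $O(t^2)$. So by \eqref{tight} the integral of $e_0$ over the layer tends to zero.

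Move the origin to an interior point of the cone, or of the intersection of the two cones. For small $z$, the set $(\overline\D+z)\cap\operatorname{supp}U$ lies in the union of a compact subset of $I\times\R^3$ and a layer as above. On the layer $\rho^2\le C|x|$ and $U^4\le C|x|^{-2}$. Hence Lemma \ref{multi} applies to $w_z$. Since $w_z$ is supported in $|x|\le|t|+C$, the limit in \eqref{lead} is zero. Thus $w_z=0$ in $\D$ for all small $z$. This gives $\xi_U(0)=0$, a contradiction.

\emph{Step 2: we may assume $r(t)\le2$.} Rescale $U$ around any sequence $(t_k,x(t_k),r(t_k))$. Along a subsequence the data and the non-linearities converge. By stability, the rescaled solutions converge in $\cH$ to a solution of \eqref{lim}, locally uniformly on its lifespan. By \eqref{proper} this solution is compact, and its parameters at each time can be taken as limit points of the rescaled parameters. By Step 1 it is global.

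It follows that $r(t)=o(|t|)$ as $|t|\to\infty$. Indeed, if $r(t_k)\ge c|t_k|\to\infty$, the rescaled times $-t_k/r(t_k)$ are bounded and the rescaled scales $r(0)/r(t_k)$ at these times tend to zero. This contradicts \eqref{proper}.

Now choose $t_k$ so that $r(t_k)-|t_k|/k$ is at least half of $\sup_t(r(t)-|t|/k)$. Then $r(t)\le2r(t_k)+|t-t_k|/k$ for all $t$. The corresponding limit is a compact solution with $r\le2$, and we call it $U$ again.

\emph{Step 3: decay away from the centre.} By \eqref{tight} and the local energy inequality, $|x(t)-x(s)|\le|t-s|+C$. Test the energy conservation law on $[s,t]$ with $x-x(s)$, cut off at distance $\Lambda=|t-s|+C+2R_\eb$. Using \eqref{tight} we get
\[
|x(t)-x(s)-\mathbf v(t-s)|\le C\eb|t-s|+C_\eb\qquad\text{for every }\eb>0.
\]
Piecewise linear interpolation with a large step gives a curve $\bar x(t)$ at bounded distance from $x(t)$, with Lipschitz constant $\theta<1$ and $\bar x(t)/t\to\mathbf v$. After a translation, $\bar x(0)=0$. Put $d(z)=|x-\bar x(t)|$ and $\mu(R)=\|U\|_{L^\infty(d\ge R)}$. By Lemma \ref{point}, $\mu(R)\le CR^{-1/2}$ for large $R$. We claim that
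\begin{equation}\label{decay}
\mu(R)\le CR^{-3/4}\quad\text{for large }R.
\end{equation}

In \eqref{duh} change the variable to $p=x+y-\bar x(t-|y|)$. Since $\theta<1$, this is a bi-Lipschitz map of $\R^3$, uniformly in $z$. The value of $d$ at the corresponding point of the cone is $|p|$. Also $|y|$ is comparable to $|p-p_0|$, where $|p_0|=d(z)$. The part of the cone where $R\le|p|<2R$ is covered by a bounded number of balls of radius $R/10$ centred on it. By \eqref{tight} and \eqref{loc}, the $L^6$ norm of $U$ on this part is at most a given $\eta>0$ once $R\ge R_0(\eta)$. By H\"older's inequality its contribution to \eqref{duh} is at most
\[
C\mu(R)^2\eta^3\frac{R^{3/2}}{R+d}\le C\eta^3\mu(R)\frac R{R+d}.
\]
For the part $|p|<R_0$ we use \eqref{cone}. Thus for $d\ge2R_0$,
\[
\mu(d)\le\frac{CR_0^{1/2}}d+C\eta^3\sum_{R=2^jR_0,\ j\ge0}\mu(R)\frac R{R+d}.
\]
For $0<\kappa<1$ let $m_\kappa=\sup_{R\ge R_0}\mu(R)/(R^{-3/4}+\kappa R^{-1/2})$, which is finite. The last inequality gives $m_\kappa\le C(R_0)+C\eta^3m_\kappa$, with $C$ independent of $\kappa$ and $R_0$. Fixing $\eta$ small and letting $\kappa\to0$ proves \eqref{decay}.

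\emph{Step 4: $U$ is a travelling wave.} Let $z$ belong to the tube $\{d\le R\}$. For $z'=(t',x')\in\D$ we have $d(z'+z)\ge(1-\theta)|x'|-R$. By \eqref{diff} and \eqref{decay}, $V_z$ satisfies \eqref{V} with $M$ depending only on $R$. It is bounded in $\D$, because $U$ is locally bounded. By \eqref{tight}, $w_z$ does not radiate. So Lemma \ref{multi} applies to every $w_z$.

Let $k(z)$ be the integer in \eqref{lead}, with $k(z)=\infty$ if $w_z=0$ in $\D$. Put $\Z_k=\{z:k(z)\ge k\}$. For $z\in\Z_k$ let $\phi_k(z)$ be the coefficient of the limit of $\lambda^{k+1}w_z(\lambda\,\cdot)$; it is zero exactly when $z\in\Z_{k+1}$. By Lemma \ref{multi}, $\phi_k$ is bounded on the intersection of $\Z_k$ with any tube.

We prove by induction that $\Z_k$ is a linear subspace and that the curve $(t,\bar x(t))$ stays at bounded distance from it. This is clear for $\Z_1=\R^4$. Suppose it holds for $\Z_k$. We have $w_{z+z'}=w_z(\cdot+z')+w_{z'}$, and a fixed translation does not affect the limit \eqref{lead}. So $\phi_k$ is additive on $\Z_k$. Being locally bounded, it is linear, and $\Z_{k+1}=\ker\phi_k$ is a subspace. The projection of the curve to $\Z_k$ lies in a tube, so $\phi_k$ is bounded along it. Since $\Z_k$ is finite dimensional, this projection stays at bounded distance from $\ker\phi_k$. The induction is complete.

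The decreasing subspaces $\Z_k$ stabilize, so the curve stays at bounded distance from $\bigcap_k\Z_k$. Dividing by $t\to\infty$ shows that this subspace contains $(1,\mathbf v)$. Thus $w_{(s,s\mathbf v)}=0$ in $\D$ for every $s$. Restricting to $t=0$ gives $U(s,x)=U_0(x-s\mathbf v)$ with $U_0\in\dot H^1$. Multiplying the equation by $U$, we find
\[
\int\big(|\nabla U_0|^2-|\mathbf v\cdot\nabla U_0|^2+U_0h(U_0)\big)dx=0.
\]
Since $|\mathbf v|<1$ and $sh(s)\ge0$, we get $U=0$. This contradicts $0\notin\K$.
\end{proof}

\section{Uniqueness of energy solutions}
In this section $u$ is an arbitrary energy solution on $[0,T]$.

\begin{prop}\label{reg}
If $\xi_u$ is strongly continuous in $\E$ at $t_0\in[0,T]$, then $u\in Y(J)$ for some relative neighbourhood $J$ of $t_0$.
\end{prop}
\begin{proof}
Write $Lu+h(u)=G$ with $G\in L^\infty L^2$. Put $b_\lambda(I)=\lambda^{3/10}\|P_\lambda u\|_{L^5(I\times\Omega)}$. By \eqref{LP},
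\begin{equation}\label{triv}
b_\lambda(I)\le C(\lambda|I|)^{1/5}\sup_t\|\xi_u\|_\E.
\end{equation}
Let $u_-=\sum_{\mu\le\lambda}P_\mu u$, $u_+=u-u_-$ and
\[
a_\lambda(I)=\sum_{\mu\le\lambda}(\mu/\lambda)^{3/40}b_\mu(I)+\sum_{\mu>\lambda}(\lambda/\mu)^{3/10}b_\mu(I).
\]
Again by \eqref{LP}, on $I$ we have
\[
\|u_+\|_{L^5L^5}\le\lambda^{-3/10}a_\lambda,\qquad\|\nabla u_-\|_{L^5L^5}\le C\lambda^{7/10}a_\lambda,\qquad\|u_-\|_{L^5L^{40/3}}\le C\lambda^{3/40}a_\lambda.
\]
Decompose $h(u)=h(u_-)+G_1+G_2$ with $|G_1|\le C|u_+||u_-|^4$ and $|G_2|\le C|u_+|^5$. Since $h(u_-)\in H^1_0$,
\[
\|P_\lambda h(u)\|_{N(I)}\le C\lambda^{-1}\|\nabla h(u_-)\|_{N(I)}+C\|G_1\|_{N(I)}+C\lambda^{3/2}\|G_2\|_{L^1L^1}\le Ca_\lambda^5.
\]
The function $P_\lambda u$ solves a finite dimensional linear equation, so \eqref{str5} applies to it. For $|I|\le1$ we obtain
\begin{equation}\label{env}
b_\lambda(I)\le C\big(\|P_\lambda\xi_u(\inf I)\|_\E+\|P_\lambda G\|_{N(I)}\big)+Ca_\lambda(I)^5.
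\end{equation}

Fix a small $\eb>0$. By continuity at $t_0$, there are $\lambda_0$ and a closed interval $J$, a relative neighbourhood of $t_0$ with $|J|\le1$, such that $\|P_\lambda\xi_u(t)\|_\E\le\eb$ for $\lambda>\lambda_0$ and $t\in J$. Shrinking $J$, we also have $\|G\|_{N(J)}\le\eb$ and, by \eqref{triv}, $b_\lambda(J)\le\eb$ for $\lambda\le\lambda_0$. Define
\[
B(\Lambda)=\sup\{b_\lambda(I):\ \lambda\ge1,\ I\subset J,\ |I|\le\Lambda/\lambda\}.
\]
By \eqref{triv}, $B(\Lambda)$ is finite and tends to zero as $\Lambda\to0$. Halving intervals shows that $B(2\Lambda)\le2B(\Lambda)$.

Let $|I|\le\Lambda/\lambda$. For $\mu\le\lambda$ we have $b_\mu(I)\le B(\Lambda)$. For $\mu>\lambda$, splitting $I$ into $\mu/\lambda$ equal parts gives $b_\mu(I)\le(\mu/\lambda)^{1/5}B(\Lambda)$. Since $\frac15<\frac3{10}$, it follows that $a_\lambda(I)\le CB(\Lambda)$. Therefore
\[
B(\Lambda)\le C_3\eb+C_3B(\Lambda)^5\quad\text{for all }\Lambda>0,
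\]
with $C_3$ independent of $\Lambda$ and $\eb$. If $B(\Lambda)\le2C_3\eb$, then $B(2\Lambda)\le4C_3\eb$, and for small $\eb$ the last inequality improves this to $B(2\Lambda)\le2C_3\eb$. By induction, $\sup_\lambda b_\lambda(J)\le2C_3\eb$.

Now \eqref{env} gives $b_\lambda(J)\le c_\lambda+C\eb^4a_\lambda(J)$ with $(c_\lambda)\in\ell^2$. The map $(b_\lambda)\mapsto(a_\lambda)$ is linear, positive, and bounded in both $\ell^\infty$ and $\ell^2$. Iterating the inequality for small $\eb$ shows that $(b_\lambda(J))\in\ell^2$. Finally, $\|u\|_{Y(J)}^2\le C\sum b_\lambda(J)^2$ by \eqref{LP}.
\end{proof}

\begin{theorem}\label{uniq}
Every energy solution of \eqref{main} is a Shatah--Struwe solution. In particular, it is determined by its initial data.
\end{theorem}
\begin{proof}
Let $\Sigma$ be the closed set of $t\in[0,T]$ which have no relative neighbourhood $J$ with $u\in Y(J)$. We must show that $\Sigma$ is empty. Since $\xi_u$ is bounded in $\E$, Theorem \ref{key} bounds the $Y$ norm of $u$ uniformly on compact subintervals of $[0,T]\setminus\Sigma$. So $u$ is a Shatah--Struwe solution on the closure of each component of this set.

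Suppose $\Sigma\ne\emptyset$. The map $\xi_u:\Sigma\to\E$ is the pointwise limit of its finite dimensional spectral projections, which are continuous. By Baire's theorem it has a point of continuity $t_0\in\Sigma$. We claim that $\xi_u$ is continuous at $t_0$ on $[0,T]$.

It suffices to consider sequences $t_n\to t_0$ with $t_n\notin\Sigma$ which lie either in one component or in pairwise distinct components. In the first case $t_0$ is an end of that component, and $\xi_u$ is continuous on its closure. In the second case the lengths of the components tend to zero. For large $n$ their left ends $s_n$ belong to $\Sigma$, and $s_n\to t_0$. Hence $\xi_u(s_n)\to\xi_u(t_0)$. The Shatah--Struwe flow is jointly continuous in time and data by Corollary \ref{global}, so $\xi_u(t_n)\to\xi_u(t_0)$ too.

Proposition \ref{reg} now gives $t_0\notin\Sigma$, a contradiction.
\end{proof}

Together with Corollary \ref{global}, this proves Theorem \ref{T1}.

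\begin{rem}
The proofs of this section also apply to $\Box u+u^5=0$ in $\R^3$ with $\xi_u\in L^\infty(0,T;\cH)$. One takes $\lambda\in2^{\mathbb Z}$, sums the low frequencies by \eqref{triv}, and uses the bound of \cite{BG} in place of Theorem \ref{key}. So the local energy inequality assumed in \cite{MP} is not needed for uniqueness.
\end{rem}

\section{Smoothing property of the solutions}
From now on $\gamma>0$ and $\alpha\in(0,\frac12)$. We adapt the time weight argument of \cite{Sav}. In the critical case a short interval need not have small Strichartz norm, so we select a suitable interval using \eqref{ets}.

\begin{theorem}\label{smooth}
Let $k=1+1/\alpha$. Every solution of \eqref{main} satisfies
\[
\|\xi_u(t)\|_{\E_1}+\|\xi_{\Dt u}(t)\|_\E\le t^{-5k}Q(\|\xi_0\|_\E+\|g\|),\qquad0<t\le1.
\]
\end{theorem}
\begin{proof}
We write $Q$ for $Q(\|\xi_0\|_\E+\|g\|)$. By continuous dependence and weak lower semicontinuity we may assume $\xi_0=(u_0,u_1)\in\E_1$.

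We first check that $v=\Dt u$ belongs to $X(0,1)$. Let $L\tilde u=g-f(u_0)$, $\xi_{\tilde u}(0)=\xi_0$. Then $\Dt\tilde u$ solves the homogeneous linear equation with data in $\E$. So $\xi_{\tilde u}$ is Lipschitz in $\E$ and bounded in $\E_1$, and $\|f(\tilde u)-f(u_0)\|_{N(0,\sigma)}=O(\sigma)$. By \eqref{stab}, $\|\xi_u(\sigma)-\xi_0\|_\E=O(\sigma)$. By \eqref{stab} again, the difference quotients of $u$ are bounded in $X(0,1)$. Thus $v\in X(0,1)$ and $Lv=-f'(u)v\in N(0,1)$. Proposition \ref{lin} gives $\xi_v\in L^2(0,1;\E_\alpha)$.

By \eqref{ets}, $[0,t]$ splits into at most $Q$ intervals on which $\|f'(u)\|_{L^{5/4}L^{5/2}}\le\eb$, where $\eb$ is a small constant. One of them has length $\delta\ge t/Q$; let $s\in[0,\delta]$ be the time measured from its left end. The function $y=s^kv$ has zero data and solves
\[
Ly=-f'(u)y+2ks^{k-1}\Dt v+k(k-1)s^{k-2}v+\gamma ks^{k-1}A^\alpha v.
\]
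Apply Proposition \ref{lin} and absorb the first term. This gives
\[
\|y\|_X+\|s^k\xi_v\|_{L^2\E_\alpha}\le Q+C\|s^{k-1}\xi_v\|_{L^2\E}.
\]
Equation \eqref{main} shows that $\|\xi_v\|_{\E_{-1}}\le Q$. Since $k-1=k/(1+\alpha)$, interpolation gives
\[
s^{k-1}\|\xi_v\|_\E\le\|s^k\xi_v\|_{\E_\alpha}^{1/(1+\alpha)}\,Q.
\]
By Young's inequality, $\|y\|_X\le Q$. Hence $\|\xi_v\|_\E\le Q\delta^{-k}$ at the right end of the interval. Applying \eqref{str} on the remaining intervals, we get $\|\xi_v(t)\|_\E\le Qt^{-k}$.

At time $t$ we now have $Au+h(u)=G$ with $\|G\|\le Qt^{-k}$. Since $sh(s)\ge0$, testing with $(\pm u-A^{-1}|G|)_+$ gives $|u|\le A^{-1}|G|\le C\|G\|$. Therefore $\|Au\|\le\|G\|+C\|G\|^5$.
\end{proof}

\section{Smooth attractors}
By Theorem \ref{T1}, the energy solutions define a continuous semigroup $S_t\xi_0=\xi_u(t)$ in $\E$. A \emph{global attractor} is a compact, strictly invariant set which attracts bounded sets. An \emph{exponential attractor} is a compact, positively invariant set of finite fractal dimension which attracts bounded sets at an exponential rate. With the estimates above, both are constructed as in \cite{Sav}.

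\begin{theorem}\label{attr}
The semigroup $S_t$ has a global attractor $\mathcal A$ and an exponential attractor $\mathcal M\supset\mathcal A$. Both are bounded in $\E_1$.
\end{theorem}
\begin{proof}
By \eqref{dis} there is an absorbing ball $\mathcal B_0\subset\E$. Let $\mathcal B$ be the closure in $\E$ of $\bigcup_{t\ge1}S_t\mathcal B_0$. It is absorbing and positively invariant. By Theorem \ref{smooth} it is bounded in $\E_1$, hence compact in $\E$. A continuous semigroup with a compact absorbing set has a global attractor contained in that set \cite{Tem}.

Solutions starting in $\mathcal B$ are uniformly bounded in $L^\infty(\Omega)$, so any two of them satisfy $\|f(u^1)-f(u^2)\|\le C\|u^1-u^2\|$. Duhamel's formula and the last estimate of Proposition \ref{lin} give
\[
\|S_1\xi_1-S_1\xi_2\|_{\E_\alpha}\le C\|\xi_1-\xi_2\|_\E,\qquad\xi_1,\xi_2\in\mathcal B.
\]
Since $\E_\alpha$ is compactly embedded in $\E$, this estimate implies that $S_1:\mathcal B\to\mathcal B$ has an exponential attractor $\mathcal M_d$ \cite{EMZ}. The map $(t,\xi)\mapsto S_t\xi$ is Lipschitz on $[0,1]\times\mathcal B$, by Corollary \ref{global} and the bound in $\E_1$. Hence $\mathcal M=\bigcup_{0\le t\le1}S_t\mathcal M_d$ is an exponential attractor for $S_t$. It attracts the invariant set $\mathcal A$, and therefore contains it.
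\end{proof}

\end{document}
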